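\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\allowdisplaybreaks

\title{Pleijel's Nodal Domain Theorem with Constant 0.68}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The constant $0.691\ldots$ in Pleijel's bound on the number of nodal domains is lowered to $0.68$, for every bounded planar domain. The proof combines a capacitary form of the Faber--Krahn inequality with a honeycomb-type packing inequality for condensers.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\mathbb R^2$ be a bounded open set with Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\cdots$, and let $N_n$ count the nodal domains of an eigenfunction belonging to $\lambda_n$. Pleijel \cite{Pl} showed that
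\be\label{pleijel}
\limsup_{n\to\infty}\frac{N_n}n\le\Big(\frac2j\Big)^2=0.69166\ldots,
\ee
where $j=2.404825\ldots$ is the first zero of $J_0$. Rectangles attain $2/\pi=0.636\ldots$, and Polterovich \cite{Po} conjectured that this is the true constant.

Bourgain \cite{B} lowered the right side of \eqref{pleijel} by about $3\cdot10^{-9}$, using the stability of the Faber--Krahn inequality and the packing density of discs. Steinerberger \cite{St} obtained a non-explicit gain along related lines. Both arguments are discussed in \cite{HH}, and we know of no better bound for general domains. In this note we obtain a gain of more than $10^{-2}$.

Recall how \eqref{pleijel} arises. The nodal domains $\Omega_1,\ldots,\Omega_N$ are disjoint and satisfy $\lambda_1(\Omega_i)\le\lambda_n$. By Faber--Krahn each has area at least $\pi j^2/\lambda_n$, so
\be\label{fk}
\lambda_n|\Omega|\ge\pi j^2N,\qquad \pi j^2=18.1684\ldots.
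\ee
One concludes with Weyl's law $\lambda_n|\Omega|\sim4\pi n$. We improve the constant in \eqref{fk}.

\bigskip
\noindent{\bf Proposition.}
{\it Let $\Omega\subset\mathbb R^2$ be bounded and open, and let $\Lambda$ be sufficiently large, depending only on $\Omega$. If $\Omega_1,\ldots,\Omega_N$ are disjoint open subsets of $\Omega$ with $\lambda_1(\Omega_i)\le\Lambda$, then
\be\label{main}
\Lambda|\Omega|\ge18.48\,N.
\ee
Consequently
\be\label{nodal}
\limsup_{n\to\infty}\frac{N_n}n\le\frac{4\pi}{18.48}<0.68.
\ee}
\bigskip

Regular hexagons show that the constant in \eqref{main} cannot exceed $18.59\ldots$, which would correspond to about $0.676$ in \eqref{nodal}. The hexagonal conjecture (see \cite{CL,HH}) asserts that this value is sharp. Hexagonal lower bounds are available for convex cells \cite{BFVV,Li}, but nodal domains need not be convex. The Proposition covers nearly three quarters of the distance from $\pi j^2$ to the hexagonal value, with no assumption on the cells. It settles neither conjecture.

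The proof has two ingredients. The first (Lemma \ref{levels}) replaces each cell by a family of condensers, formed from the level sets of its ground state. It is based on the comparison arguments of Talenti \cite{T} and Chiti \cite{Ch}, and on averaging capacities over levels as in Maz'ya \cite{M}.

The second (Lemma \ref{packing}) says that, on average, many disjoint condensers miss equality in Carleman's inequality between area and capacity \cite{Ca} by a definite amount. We first rearrange the cells so as to minimize the total capacity. As in the classical theory of extremal decompositions \cite{S}, the minimizer is described by a quadratic differential, whose trajectories form conformal rectangles. There are at most six rectangle ends per plate on average. A conformal map of a rectangle cannot follow two circles bending in opposite directions, and this is the source of the gain. To measure it we attach to each side of each edge a correction to the area, in such a way that the two corrections cancel. This bookkeeping is borrowed from Hales' proof of the honeycomb theorem \cite{Ha}, though our correction is a different one.

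Both lemmas are proved in Section 2, and they are combined in Section 3. All numerical steps can be checked by hand.

\section{Preliminaries}

A closed set is called \emph{smooth} if it is the closure of a nonempty open set with smooth compact boundary. We write $\nu(K)$ for the number of components of $K$. Put $T=1/\sqrt2$ and
$$
\langle f\rangle=\int_0^Tf(t)\,4t\,dt,
$$
so that $\langle1\rangle=1$.

We begin with the model cell, the disc of radius $j$. Let $F(m)=J_0(2\sqrt m)$ and $m_*=j^2/4$. Then $(mF')'=-F$, and $F$ decreases from $1$ to $0$ on $[0,m_*]$. The ground state of the disc is $u_0(z)=cF(|z|^2/4)$, where we fix $c$ by $-cm_*F'(m_*)=1$. Set
$$
m_0(t)=\frac{|\{u_0>t\}|}{4\pi},\qquad\text{and}\qquad x(t)=\log\frac{m_*}{m_0(t)}\quad\text{for }0\le t<c.
$$
The function $\Phi(t)=-cm_0F'(m_0)$ satisfies $\Phi(0)=1$, $\Phi(c)=0$, $x'=1/\Phi$ and $(\Phi^2)'=-2tm_0$. Thus $1-m_*t^2\le\Phi^2\le1$. Since $m_*<2$, it follows that $c>T$ and
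\be\label{xprop}
x(t)\ge t,\qquad(1-2t^2)\,x'(t)^2\le1\qquad(0\le t\le T).
\ee

In the first lemma, any excess of capacity or of components over the model is controlled by an excess of area.

\begin{lemma}\label{levels}
Let $D$ be a bounded domain with smooth boundary and $\lambda_1(D)\le1$. For almost every $t\in(0,T)$ there are a smooth compact set $K_t\subset D$ and a function $0\le f_t\in H^1_0(D)$, equal to $1$ on $K_t$, such that
\be\label{area}
|K_t|=\pi j^2e^{-x(t)}+4\pi d(t)\quad\text{with }d(t)\ge0,
\ee
\be\label{excess}
\Big\langle\frac{x^2}{4\pi}\int|\nabla f_t|^2-x\Big\rangle\le\frac12\langle d\rangle,
\qquad
\big\langle\nu(K_t)-1\big\rangle\le3\langle d\rangle.
\ee
\end{lemma}

\begin{proof}
Let $u>0$ be the ground state of $D$, so that $-\Delta u\le u$, and let $m(t)=|\{u>t\}|/4\pi$. As $u$ is analytic, its critical set is null and $m$ is absolutely continuous. By Faber--Krahn $m(0)\ge m_*$, so we may multiply $u$ by a constant to achieve $m(T)=m_0(T)$. Put $d=m-m_0$ and, for regular values $t<T$,
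$$
K_t=\{u\ge t\},\qquad f_t=\frac{x(\min(u,t))}{x(t)}.
$$

Define $g=-F/F'$ on $[0,m_*]$ and $g(m)=m_*-m$ for $m\ge m_*$. If $m_*=m_1<m_2<\cdots$ are the zeros of $F$, the product formula for $J_0$ gives
$$
g(m)=\Big(\sum_k\frac1{m_k-m}\Big)^{-1}\qquad(0\le m<m_*).
$$
Hence $g$ is concave on $[0,\infty)$, with $g(0)=1$ and $-1\le g'\le0$. Note that $-tm_0'=g(m_0)$.

Let $C$ be a union of components of $\{u>t\}$, and suppose that $m_C=|C|/4\pi<m_*$. Let $u^*$ be the decreasing rearrangement of $u|_C$, as a function of $m\in[0,m_C]$, and let $I(m)=\int_0^mu^*$. Talenti's inequality \cite{T} reads $-m(u^*)'\le I$. Therefore
$$
(IF+mF'u^*)'=F'\cdot\big(I+m(u^*)'\big)\le0.
$$
Integrating over $[0,m_C]$ gives
\be\label{chiti}
\frac1{4\pi}\int_Cu\le\frac{t\,m_C}{g(m_C)},
\ee
with equality for the model. If $t$ is regular, the isoperimetric and Cauchy--Schwarz inequalities give $4\pi|C|\le\int_Cu\cdot\int_{\partial C}|\nabla u|^{-1}$. Thus
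$$
\frac t{4\pi}\int_{\partial C}\frac1{|\nabla u|}\ge g(m_C),
$$
and this is trivially true when $m_C\ge m_*$ as well. We sum over the components, using $g(a)+g(b)\ge g(a+b)+g(0)$, and subtract the equation for $m_0$. The result is
\be\label{ode}
-td'(t)\ge g(m(t))-g(m_0(t))+\nu(K_t)-1\qquad\text{for a.e. }t<T.
\ee
In particular $d$ is nonincreasing wherever it is negative. Since $d(T)=0$, we get $d\ge0$ on $(0,T)$, which is \eqref{area}. Now \eqref{ode} implies $\nu(K_t)-1\le d-td'$, and an integration by parts gives the second inequality in \eqref{excess}.

For the first one, let $H(0)=0$, $H'(s)=(1-2s^2)x'(s)^2$ for $s<T$, and $H'(s)=0$ for $s>T$. Then
$$
\Big\langle\frac{x^2}{4\pi}\int|\nabla f_t|^2\Big\rangle
=\frac1{4\pi}\int H'(u)|\nabla u|^2
\le\frac1{4\pi}\int uH(u)=\int_0^\infty(sH)'\,m(s)\,ds.
$$
For the model this is an equality, and its value is $\langle x\rangle$, because there $\int|\nabla f_t|^2=4\pi/x(t)$. It remains to bound $\int_0^\infty(sH)'d(s)\,ds$. On $(T,\infty)$ the factor $(sH)'$ is a positive constant, and $\int_T^\infty d\le0$ by \eqref{chiti} with $C=\{u>T\}$. On $(0,T)$ we have $(sH)'\le2s$ by \eqref{xprop}, so this interval contributes at most $\frac12\langle d\rangle$.
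\end{proof}

We turn to the packing inequality. Fix an integer $M\ge1$ and put
\be\label{eta}
\eta(t)=\frac{0.9025}{54}\sum_{k=1}^M\frac{\tanh3kt}{k^3}.
\ee

\begin{lemma}\label{packing}
Let $G$ be a bounded open set with smooth boundary, let $K_0=\mathbb R^2\setminus G$, and let $K_1,\ldots,K_N\subset G$ be disjoint smooth compact sets. Let $f_0,\ldots,f_N\in H^1_{\rm loc}(\mathbb R^2)$ be nonnegative, with $f_i=1$ on $K_i$ and $f_if_l=0$ for $i\ne l$. Put $\nu=\sum_{i=0}^N\nu(K_i)$. If $0<t\le T$ and $x\ge t$, there are numbers $x_1,\ldots,x_N\ge0$ such that
\be\label{pack1}
|G|\ge\sum_{i=1}^N|K_i|\,e^{x_i},
\ee
\be\label{pack2}
\sum_{i=1}^Nx_i\ge\big(2x+\eta(t)\big)N-\frac{x^2}{4\pi}\sum_{i=0}^N\int|\nabla f_i|^2-\frac{\nu-N}{16}.
\ee
\end{lemma}

\begin{proof}
We shall use the following elementary inequality, whose proof is postponed.

\medskip
\noindent{\bf Claim.}
{\it Let $0\le b_k\le1$ and $0\le s_k\le b_k/(6k)$ for $k\ge1$, with $b_1\ge0.236$ and $b_k=0$ for $k>M$. Put
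$$
\beta=2\sum_ks_k^2,\qquad\alpha=\sum_k\frac{2b_k-b_k^2}{18k^2}-\beta,
$$
$$
p=2.72\,\alpha+1.965\,\beta,\qquad q=1.8\,\alpha+2\beta.
$$
For $0<a\le\frac25$ and $0\le\mu\le\frac94$ let $\sigma=a\mu$, $\rho_k=a(\mu-b_k)/k$, and
$$
S=\Big(\frac{\sin\pi\sigma}{\pi\sigma}\Big)^2,\qquad
\ve=2S\sum_{k\ge1}\Big(\frac1{1-\sigma^2/k^2}-\frac{\cosh^2s_k}{1-\rho_k^2}\Big).
$$
Then $p<\frac14$, $\ve>-1$ and
\be\label{claim}
\mu(2+p-\mu)\le(1+\ve)\Big(1+\frac{\kappa q}{6a}\Big),
\ee
where $\kappa=1$ if $a<\frac25$ and $\kappa=0$ if $a=\frac25$.}

\medskip
\noindent{\bf Step 1. Minimizing the capacity.}

Let $R=\mathbb R^2\setminus\bigcup_{i=0}^NK_i$. If a component of $R$ borders only one $K_i$, we add it to $K_i$, and on it we set $f_i=1$ and $f_l=0$ for $l\neq i$. This does not increase $\nu$, $|G|$ or the Dirichlet integrals. So we may assume that there is no such component.

Put $h=x/2$. We minimize $\sum_{i=0}^N\int_R|\nabla v_i|^2$ over nonnegative $v_i\in H^1(R)$ with $v_iv_l=0$ for $i\ne l$ and $v_i=hf_i$ on $\partial R$. By Conti, Terracini and Verzini \cite[Sections 3, 5, 8]{CTV}, a minimizer exists, it is Lipschitz on $\overline R$, and each $v_i$ is harmonic where it is positive. By the maximum principle and Hopf's lemma, $v_i<h$ in $R$ and $\nabla v_i\ne0$ on $\partial K_i$.

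The minimizer is stationary under compactly supported deformations of $R$. This means that the Hopf differential
$$
\Psi\,dz^2=\sum_i(2\partial_zv_i)^2\,dz^2
$$
is holomorphic. It does not vanish near $\partial R$, so it has finitely many zeros. Near any other point we may use the coordinate $\int\sqrt\Psi\,dz$. In this coordinate, at almost every point exactly one $\nabla v_i$ is nonzero, and it equals $(\pm1,0)$. Since $\sum v_i$ is harmonic where positive, it is locally the distance to a vertical line.

Call the horizontal curves of these coordinates \emph{trajectories}, and measure length in the metric $|\Psi|^{1/2}|dz|$. The trajectories are normal to $\partial R$. Along one that starts on $\partial K_i$ and meets no zero of $\Psi$, the function $v_i$ falls from $h$ to $0$ at unit speed. Then some $v_l$ rises from $0$ to $h$, and the trajectory ends on $\partial K_l$. Apart from the finitely many that end at a zero, all trajectories are of this kind.

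\medskip
\noindent{\bf Step 2. Counting rectangles.}

Mark the points of $\partial R$ whose trajectory runs into a zero. If a boundary curve receives no mark, its trajectories sweep out an annular component of $R$, and we mark both ends of one of them.

Suppose that $R$ has $\nu'$ components. Then $\partial R$ consists of $\nu+\nu'-1$ curves, so $R$ has Euler characteristic $\nu'-\nu+1$. By the Poincar\'e--Hopf formula the orders of the zeros of $\Psi$ add up to $2(\nu-\nu'-1)$. At a zero of order $m$ there are $m+2\le3m$ ends of trajectories. Hence the number of marks is at most
$$
6(\nu-\nu'-1)+2\nu'\le6\nu.
$$

The marks cut $\partial R$ into at most $6\nu$ arcs. The trajectories join these arcs in pairs and sweep out disjoint rectangles of height $2h$, which fill $R$ up to finitely many curves. We cut each rectangle along trajectories into pieces of width $4\pi/5$ and at most one narrower piece. Then we cut every piece in two along its middle line, where all $v_i$ vanish.

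Let $\mathcal E_i$ be the set of halves attached to $K_i$. Write $\ell_e=2\pi a_e$ for the width of $e$, so that $a_e\le\frac25$. Let $\gamma_i=\sum_{e\in\mathcal E_i}a_e$, and let $n_i$ be the number of $e\in\mathcal E_i$ with $a_e<\frac25$. We have $\int_R|\nabla v_i|^2=2\pi h\gamma_i$. The count above and comparison with the competitor $(hf_i)$ give
\be\label{count}
\sum_in_i\le6\nu,\qquad x\sum_i\gamma_i\le\frac{x^2}{4\pi}\sum_i\int|\nabla f_i|^2.
\ee

We parametrize $e\in\mathcal E_i$ by $z_e(\tau,\theta)$, $0<\tau<h$, $0<\theta<\ell_e$, in such a way that $v_i(z_e)=\tau$ and $z_e$ is holomorphic in $-\tau+\mathrm i\theta$. Thus $\partial_\tau z_e=\mathrm i\,\partial_\theta z_e$. If $e'$ is the other half of the same piece, then
\be\label{match}
z_{e'}(0,\theta)=z_e(0,\ell_e-\theta).
\ee
Let $A_i(\tau)$ be the area of $K_i\cup\{v_i>\tau\}$ for $i\ge1$, and of $R\cap\{v_0>\tau\}$ for $i=0$. From now on we disregard the finitely many levels $\tau$ that contain a zero of $\Psi$. Then
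\be\label{coarea}
-A_i'(\tau)=\sum_{e\in\mathcal E_i}\int_0^{\ell_e}|\partial_\theta z_e|^2\,d\theta.
\ee
For $i\ge1$ the arcs $z_e(\tau,\cdot)$, $e\in\mathcal E_i$, join up into finitely many closed curves, which form the oriented boundary of $K_i\cup\{v_i>\tau\}$.

\medskip
\noindent{\bf Step 3. Correcting the area.}

For $k\le M$ and $0\le\tau<t/2$ put
$$
s_k(\tau)=\frac{\sinh(3kt-6k\tau)}{6k\cosh3kt},\qquad
b_k(\tau)=-s_k'(\tau)=\frac{\cosh(3kt-6k\tau)}{\cosh3kt},
$$
and put $s_k=b_k=0$ otherwise. Note that $t/2\le h$. Since $1/\cosh3T>0.236$, the Claim applies for $\tau<t/2$. For $\tau>t/2$ we have $p=q=\ve=0$, and its conclusions hold trivially.

Fix $e$ and drop it from the notation. Expand $\partial_\theta z=\sum_{k\in\mathbb Z}c_k(\tau)e^{\mathrm ik\theta/a}$ on $(0,\ell)$. For $k\ne0$ set
$$
\zeta_k=c_k-c_0=\frac{\mathrm ik}{a\ell}\int_0^\ell z\,e^{-\mathrm ik\theta/a}\,d\theta.
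$$
The second expression shows that $\zeta_k$ is continuous on $[0,h]$ and that $\zeta_k'=-(k/a)c_k$. By Parseval's formula, the signed area between the arc $z(\tau,\cdot)$ and its chord is
$$
B(\tau)=\frac12\im\int_0^\ell\overline{(z-z(\tau,0))}\,\partial_\theta z\,d\theta
=\frac\ell2\sum_{k\ne0}\frac ak|\zeta_k|^2.
$$
Here and below the terms $k$ and $-k$ are summed together. With $E_k=e^{2s_{|k|}}$, define the correction
$$
Z(\tau)=\frac\ell2\sum_{k\ne0}\frac ak(E_k-1)|\zeta_k|^2.
$$
By \eqref{match}, passing from $e$ to $e'$ exchanges $|\zeta_k(0)|$ and $|\zeta_{-k}(0)|$. Hence
\be\label{cancel}
Z_e(0)+Z_{e'}(0)=0,\qquad Z_e(h)=0.
\ee

Let $0\le\mu\le\frac94$, take $\sigma,\rho_k,S,\ve$ from the Claim, and put $\rho_{-k}=-\rho_k$. Both $\sigma$ and $|\rho_k|$ are at most $0.9$. Consider
$$
W=\int_0^\ell|\partial_\theta z|^2\,d\theta-Z'-2\mu(B+Z).
$$
Substituting $c_k=\zeta_k+c_0$ and completing the square in each $\zeta_k$, we find
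\begin{align*}
\frac W\ell&=|c_0|^2+\sum_{k\ne0}\Big(|c_k|^2+(E_k-1)\re(c_k\bar\zeta_k)-E_k\rho_k|\zeta_k|^2\Big)\\
&=|c_0|^2+\sum_{k\ne0}\Big(E_k(1-\rho_k)|\zeta_k|^2+(E_k+1)\re(\bar c_0\zeta_k)+|c_0|^2\Big)\\
&\ge|c_0|^2\Big[1+\sum_{k\ne0}\Big(1-\frac{\cosh^2s_{|k|}}{1-\rho_k}\Big)\Big]
=|c_0|^2\Big(\pi\sigma\cot\pi\sigma+\frac\ve S\Big).
\end{align*}
The last equality is the partial fraction expansion of the cotangent.

Join the endpoints of $z(\tau,\cdot)$ by the circular arc that turns counterclockwise through the angle $2\pi\sigma$. Let $L$ be its length, and $B^\circ$ the area between it and the chord. The chord has length $\ell|c_0|$, so
$$
\ell|c_0|^2=\frac{SL^2}\ell,\qquad\ell|c_0|^2\,\pi\sigma\cot\pi\sigma=\frac{L^2}\ell-2\mu B^\circ.
$$
We have shown that
\be\label{edge}
W_e\ge(1+\ve_e)\frac{L_e^2}{\ell_e}-2\mu B_e^\circ.
\ee

\medskip
\noindent{\bf Step 4. Summing over a cell.}

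Put $\tilde A_i=A_i+\sum_{e\in\mathcal E_i}Z_e$. For $i\ge1$ let
$$
\mu_i(\tau)=\max\Big(0,\ 2+p(\tau)-\gamma_i-\frac{n_i}6q(\tau)\Big)\le\frac94,
$$
and let $\mu_0=0$. We assert that
\be\label{gronwall}
-\tilde A_i'\ge2\mu_i\tilde A_i.
\ee
If $\mu_i=0$, this follows from \eqref{coarea}, \eqref{edge} and $\ve_e>-1$.

Suppose that $\mu=\mu_i>0$. Summing \eqref{claim} over $\mathcal E_i$, with weights $a_e/(1+\ve_e)$, gives
$$
\mu(2+p-\mu)\sum_e\frac{a_e}{1+\ve_e}\le\gamma_i+\frac{n_i}6q=2+p-\mu.
$$
Thus $\mu\sum_e\ell_e/(1+\ve_e)\le2\pi$. Replace each arc $z_e(\tau,\cdot)$ by its circular arc. The resulting closed curves have total signed area $A^\circ=A_i+\sum_e(B_e^\circ-B_e)$. The isoperimetric inequality holds for the signed area of closed curves, whether or not they are simple. Together with Cauchy--Schwarz it gives
$$
2\mu A^\circ\le\frac\mu{2\pi}\Big(\sum_eL_e\Big)^2\le\sum_e(1+\ve_e)\frac{L_e^2}{\ell_e}.
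$$
By \eqref{coarea} and \eqref{edge}, the quantity $-\tilde A_i'-2\mu\tilde A_i$ is at least the right side minus the left side. This proves \eqref{gronwall}.

Let $x_i=2\int_0^h\mu_i\,d\tau$. Integrating \eqref{gronwall} gives $\tilde A_0(0)\ge0$ and $\tilde A_i(0)\ge|K_i|e^{x_i}$ for $i\ge1$. By \eqref{cancel}, $\sum\tilde A_i(0)=\sum A_i(0)\le|G|$, and \eqref{pack1} follows. Moreover, by \eqref{count},
\be\label{sumx}
\sum_{i=1}^Nx_i\ge2xN-\frac{x^2}{4\pi}\sum_{i=0}^N\int|\nabla f_i|^2+2N\int_0^h(p-q)-2(\nu-N)\int_0^hq.
\ee
On $(0,t/2)$ we have $(s_kb_k)'=-b_k^2-36k^2s_k^2$. Hence, for $k\le M$,
$$
\int_0^hb_k=\int_0^h(b_k^2+36k^2s_k^2)=\frac{\tanh3kt}{6k}.
$$
Since $6ks_k\le b_k$, it follows that
$$
2\int_0^h\alpha=\frac1{54}\sum_{k=1}^M\frac{\tanh3kt}{k^3},\qquad\int_0^h\beta\le\frac12\int_0^h\alpha.
$$
As $p-q=0.92\,\alpha-0.035\,\beta$, we obtain $2\int(p-q)\ge\eta(t)$. Likewise $2\int q\le2.8\,\zeta(3)/54<\frac1{16}$. So \eqref{sumx} implies \eqref{pack2}.

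\medskip
\noindent{\bf Proof of the claim}

We have $\alpha,\beta\ge0$, and $\omega=\alpha+\beta$ satisfies
$$
0.023\le\omega\le\frac{\pi^2}{108}<0.092.
$$
Hence $p\le2.72\,\pi^2/108<\frac14$ and $1.8\,\omega\le q\le2\omega$. Also $\sinh^2s_k\le1.01\,s_k^2$, because $s_k\le\frac16$. The $k$th term of $\ve$ equals
\be\label{term}
\frac{2S}{1-\rho_k^2}\Big(\frac{a^2(2\mu b_k-b_k^2)}{k^2-\sigma^2}-\sinh^2s_k\Big).
\ee
Whenever a quadratic polynomial is said to be positive below, its discriminant is negative.

\medskip
\noindent{\bf Case 1.} $\mu\le\frac12$.

Here $|\rho_k|\le0.4$, $\sigma\le0.2$ and $2\mu b_k-b_k^2\ge2\mu-1$. By \eqref{term},
$$
\ve\ge-\frac1{0.84}\Big(\frac{0.32}{0.96}\cdot\frac{\pi^2}6(1-2\mu)+1.01\beta\Big)\ge-0.66(1-2\mu)-0.111>-1.
$$
Thus $1+\ve-\mu(\frac94-\mu)\ge\mu^2-0.93\mu+0.229>0$, which gives \eqref{claim}.

\medskip
From now on $\mu>\frac12$, so that $|\rho_k|\le\sigma/k$. Put
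$$
r=6\sigma,\qquad y=\frac1\mu,\qquad w=1-y,\qquad\psi=\psi(r)=Sr^2=\frac{36}{\pi^2}\sin^2\frac{\pi r}6,
$$
$$
y_*=\min(y,1-w^2),\qquad X=r^2(1-w^2)-1.01,\qquad X_*=\min(X,SX).
$$
The factor $S_k=S/(1-\sigma^2/k^2)$ lies in $[S,1]$, by the product formula for the sine. The term \eqref{term} is at least
$$
S_k\Big(r^2\,\frac{b_k^2(1-w^2)+2b_k(1-b_k)y}{18k^2}-2.02\,s_k^2\Big).
$$
Using $2s_k^2\le b_k^2/(18k^2)$ and summing over $k$, we get
\be\label{epslower}
\ve\ge\alpha\psi y_*+\beta X_*\ge-0.093.
\ee

\medskip
\noindent{\bf Case 2.} $\mu\ge\frac74$.

Then $\mu(2+p-\mu)\le\frac78<1+\ve$.

\medskip
It remains to treat $\frac12<\mu<\frac74$. In this range $-1<w<\frac37$ and $1/(\omega y)>5.4$. For $w\ge0$ we even have $1/(\omega y)>10.8$. The right side of \eqref{claim} minus the left side, divided by $\mu$, equals
$$
\ve\Big(y+\frac{\kappa q}r\Big)+\frac{\kappa q}r-p+\frac{w^2}y.
$$
By \eqref{epslower} this is at least $\alpha U+\beta V$, where
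\begin{align*}
U&=\psi y_*\Big(y+\frac{\kappa q}r\Big)+\frac{w^2}{\omega y}+\frac{1.8\kappa}r-2.72,\\
V&=X_*\Big(y+\frac{\kappa q}r\Big)+\frac{w^2}{\omega y}+\frac{2\kappa}r-1.965.
\end{align*}
We show that $U,V\ge0$. Note that $r\le2.4\mu$, with equality exactly when $\kappa=0$.

\medskip
\noindent{\bf Case 3.} $\kappa=1$ and $r\le2.4$.

The function $\psi$ is increasing on $[0,3]$, convex on $[0,1.5]$ and concave on $[1.5,3]$, and $\psi(2.4)=3.299\ldots$. Comparison with the tangent at $r=1$ gives
\be\label{tangent}
1.654\,r-0.743\le\psi\le3.3.
\ee

We start with $U$. If $w\ge0$, then $y_*=y$, and the first two terms of $U$ add up to at least $\psi(1-w)(1-w+1.8\omega/r)+w^2/\omega$. The minimum of this over $w$ is
\be\label{umin}
\frac{\psi\,(1+1.8\omega/r-0.81S\omega^3)}{1+\omega\psi}\ge\frac{\psi\,(1+1.78\omega/r)}{1+\omega\psi}.
\ee
If $w\le0$, then $y_*=1-w^2$ and $-w\ge w^2$. The same two terms are now at least $\psi(1+q/r)(1-w^2)+5.4w^2$. Since $\psi(1+q/r)<5.4$, this is at least $\psi(1+q/r)$, and the right side of \eqref{umin} is again a lower bound.

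That bound increases with $\psi$. By \eqref{tangent}, $U\ge0$ therefore follows from
$$
1.654\,r^2-3.463\,r+1.8+\omega\,(1.654\,r-0.743)(3.58-2.72\,r)\ge0.
$$
The left side is affine in $\omega$. For $\omega=0.023$ it is at least $1.55\,r^2-3.281\,r+1.738>0$. For $\omega=0.092$ it is at least $1.24\,r^2-2.733\,r+1.555>0$.

Next consider $V$ when $X<0$. Put $Y=-X\in(0,1.01)$. By the binomial series,
$$
\frac1r=\Big(\frac{1-w^2}{1.01-Y}\Big)^{1/2}\ge(1-w^2)(0.995+0.492\,Y+0.365\,Y^2).
$$
Since $q\le0.184$, this gives
$$
\frac{2-qY}r\ge(1-w^2)(1.99+0.8\,Y+0.57\,Y^2).
$$
The last factor is less than $3.4$. Hence
$$
V\ge0.025-0.2\,Y+0.57\,Y^2+Yw+2w^2\ge0.025-0.2\,Y+0.445\,Y^2>0.
$$

Finally let $X\ge0$. Then $\xi=1-1/r$ lies in $(0,\frac7{12}]$, and $X_*=P-\psi w^2$ with $P=S(r^2-1.01)\in[0,3.3]$. The first two terms of $V$ add up to at least $P$ if $w\le0$, and to at least $P(1-w)+7.5w^2$ if $w\ge0$. Both quantities are at least $P-P^2/30$. By \eqref{tangent} and $r\ge1+\xi$,
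$$
P+0.01\ge\psi\,(2\xi-\xi^2)\ge(0.91+1.65\,\xi)(2\xi-\xi^2)\ge1.82\,\xi+1.4\,\xi^2.
$$
The last expression is at most $2.64\,\xi$, and $P-P^2/30$ has derivative in $[0,1]$ for $0\le P\le15$. Thus $P-P^2/30\ge1.82\,\xi+1.16\,\xi^2-0.01$, and
$$
V\ge0.025-0.18\,\xi+1.16\,\xi^2>0.
$$

\medskip
\noindent{\bf Case 4.} $r\ge2.4$.

Now $\mu\ge1$, $y_*=y$, and $X\ge r^2(0.824-w^2)\ge0.73\,r^2y$. Hence $U\ge U_1$ and $V\ge0.73\,U_1$, where
$$
U_1=\psi y^2+\frac{w^2}{\omega y}+\frac{1.8\kappa}r-2.72.
$$
Suppose that $\kappa=0$, so that $\sigma=0.4\mu\in[0.4,0.7]$. With $\delta=\sigma-\frac12\ge-0.1$,
$$
\sin^2\pi\sigma\ge1-\pi^2\delta^2\ge1-12\delta^2-16\delta^3=4\sigma^2(3-4\sigma).
$$
This gives $\psi y^2=5.76\,S\ge3.268-3.736(\mu-1)$, and so
$$
\mu U_1\ge0.548-3.188(\mu-1)+7.064(\mu-1)^2>0.
$$
If $\kappa=1$ and $r\ge3.6$, then $\psi(r)\ge\psi(2.4\mu)$, and the same estimate applies. If $\kappa=1$ and $r\le3.6$, then $\psi\ge3.29$, and
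$$
U_1\ge\frac\psi{1+\omega\psi}+0.5-2.72>0.
$$

\medskip
\noindent{\bf Case 5.} $\kappa=0$ and $\mu\le1$.

Put $\delta=1-\mu$. Then $S\ge0.57$, $r^2y_*=5.76(1-2\delta)$ and $X=4.75-11.52\,\delta$. Therefore
\begin{align*}
\mu U&\ge0.56-3.84\,\delta+10.8\,\delta^2>0,\\
\mu V&\ge\min\big(2.78-9.56\,\delta,\ 0.74-4.61\,\delta\big)+10.8\,\delta^2>0.
\end{align*}
All cases are now covered, and the proof of Lemma \ref{packing} is complete.
\end{proof}

\section{Proof of the Proposition}

We first evaluate the mean gain $\langle\eta\rangle$. Since $\int_0^\infty s(1-\tanh s)\,ds=\pi^2/24$,
$$
\langle\tanh3kt\rangle=1-\frac{\pi^2}{54k^2}+\frac4{9k^2}\int_{3kT}^\infty s(1-\tanh s)\,ds.
$$
For $s\ge3T$ we have $1-\tanh s\ge1.97e^{-2s}$, so the last term exceeds $0.0164$ when $k=1$. Consequently
$$
\sum_{k\ge1}\frac{\langle\tanh3kt\rangle}{k^3}>\zeta(3)-\frac{\pi^2}{54}\zeta(5)+0.0164>1.0289.
$$
By \eqref{eta} we may fix $M$ so large that $\langle\eta\rangle>0.01719$. Then
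\be\label{gain}
\pi j^2\big(1+\langle\eta\rangle\big)>18.4807.
\ee

Next we move the cells away from $\partial\Omega$. Given $\delta>0$, choose smooth functions $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, $\chi_1\in C_c^\infty(\Omega)$ and $|\Omega\cap\{\chi_2\ne0\}|<\delta$. Choose an open set $G$ with smooth boundary such that $\operatorname{supp}\chi_1\subset G\subset\Omega$. Choose also a smooth $f_0\ge0$ that equals $1$ outside $G$ and $0$ on $\operatorname{supp}\chi_1$. Below, $C$ denotes constants that depend only on these choices.

We have the identity
$$
|\nabla(\chi_1u)|^2+|\nabla(\chi_2u)|^2=|\nabla u|^2+\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)u^2.
$$
It shows that, for each $i$, one of the sets $\Omega_i\cap\{\chi_1\ne0\}$ and $\Omega_i\cap\{\chi_2\ne0\}$ has first eigenvalue less than $\Lambda'=\Lambda+C$. By Faber--Krahn the second alternative occurs for at most $\delta\Lambda'/(\pi j^2)$ indices. Label the remaining indices $1,\ldots,N'$. For each of them take a domain $D_i\subset\Omega_i\cap\{\chi_1\ne0\}$ with smooth boundary and $\lambda_1(D_i)\le\Lambda'$.

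Dilate the plane by the factor $\sqrt{\Lambda'}$. This changes neither $\int|\nabla f_0|^2$ nor $\nu(\mathbb R^2\setminus G)$. Lemma \ref{levels} now applies to each $D_i$ and provides $K_{i,t}$, $f_{i,t}$ and $d_i(t)$. For almost every $t\in(0,T)$ we apply Lemma \ref{packing} to these data with $x=x(t)$, as \eqref{xprop} permits. By \eqref{area} and $x_i\ge0$,
$$
\frac{|K_{i,t}|\,e^{x_i}}{\pi j^2}\ge1+x_i-x+\frac4{j^2}d_i(t).
$$
Inserting this in \eqref{pack1} and using \eqref{pack2}, we get
\begin{multline*}
\frac{\Lambda'|\Omega|}{\pi j^2}\ge\big(1+\eta(t)\big)N'-C\\
+\sum_{i=1}^{N'}\Big[\frac4{j^2}d_i(t)-\Big(\frac{x^2}{4\pi}\int|\nabla f_{i,t}|^2-x\Big)-\frac{\nu(K_{i,t})-1}{16}\Big].
\end{multline*}
We average over $t$. By \eqref{excess}, the mean of the $i$th bracket is at least
$$
\Big(\frac4{j^2}-\frac12-\frac3{16}\Big)\langle d_i\rangle.
$$
This is nonnegative, because $4/j^2>0.69>\frac{11}{16}$. In view of \eqref{gain},
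$$
N\le\Big(\frac{|\Omega|}{18.4807}+\frac\delta{\pi j^2}\Big)\Lambda+C.
$$
Taking $\delta$ small and then $\Lambda$ large proves \eqref{main}. Applying it to the nodal domains with $\Lambda=\lambda_n$, and using Weyl's law, gives \eqref{nodal}.
\hfill$\square$

\medskip
{\bf Remark.}
Let $\mathcal L_k(\Omega)$ be the infimum of $\max_i\lambda_1(\Omega_i)$ over partitions of $\Omega$ into $k$ cells, as in \cite{HHT}. The Proposition and the hexagonal tiling give
$$
18.48\le\liminf_{k\to\infty}\frac{|\Omega|\,\mathcal L_k(\Omega)}k\le\limsup_{k\to\infty}\frac{|\Omega|\,\mathcal L_k(\Omega)}k\le18.59\ldots.
$$
Our argument makes no use of the sign change of an eigenfunction across its nodal set. A constant below $4\pi/18.59\ldots$ in \eqref{nodal} would require some such property, one that distinguishes nodal partitions from arbitrary ones.

\begin{thebibliography}{99}

\bibitem{B} J.~Bourgain, \emph{On Pleijel's nodal domain theorem}, Int. Math. Res. Not. (2015), 1601--1612; arXiv:1308.4422.

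\bibitem{BFVV} D.~Bucur, I.~Fragal\`a, B.~Velichkov and G.~Verzini, \emph{On the honeycomb conjecture for a class of minimal convex partitions}, Trans. Amer. Math. Soc. 370 (2018), 7149--7179.

\bibitem{CL} L.~A.~Caffarelli and F.-H.~Lin, \emph{An optimal partition problem for eigenvalues}, J. Sci. Comput. 31 (2007), 5--18.

\bibitem{Ca} T.~Carleman, \emph{\"Uber ein Minimalproblem der mathematischen Physik}, Math. Z. 1 (1918), 208--212.

\bibitem{Ch} G.~Chiti, \emph{A reverse H\"older inequality for the eigenfunctions of linear second order elliptic operators}, Z. Angew. Math. Phys. 33 (1982), 143--148.

\bibitem{CTV} M.~Conti, S.~Terracini and G.~Verzini, \emph{A variational problem for the spatial segregation of reaction-diffusion systems}, Indiana Univ. Math. J. 54 (2005), 779--815; arXiv:math/0312210.

\bibitem{Ha} T.~C.~Hales, \emph{The honeycomb conjecture}, Discrete Comput. Geom. 25 (2001), 1--22.

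\bibitem{HH} B.~Helffer and T.~Hoffmann-Ostenhof, \emph{A review on large $k$ minimal spectral $k$-partitions and Pleijel's theorem}, Contemp. Math. 640 (2015), 39--57.

\bibitem{HHT} B.~Helffer, T.~Hoffmann-Ostenhof and S.~Terracini, \emph{Nodal domains and spectral minimal partitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 101--138.

\bibitem{Li} Y.~Li, \emph{A proof of the polygonal Faber--Krahn inequality}, preprint (2026), arXiv:2611.27968.

\bibitem{M} V.~Maz'ya, \emph{Sobolev Spaces}, 2nd ed., Springer, 2011.

\bibitem{Pl} \AA.~Pleijel, \emph{Remarks on Courant's nodal line theorem}, Comm. Pure Appl. Math. 9 (1956), 543--550.

\bibitem{Po} I.~Polterovich, \emph{Pleijel's nodal domain theorem for free membranes}, Proc. Amer. Math. Soc. 137 (2009), 1021--1024.

\bibitem{St} S.~Steinerberger, \emph{A geometric uncertainty principle with an application to Pleijel's estimate}, Ann. Henri Poincar\'e 15 (2014), 2299--2319.

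\bibitem{S} K.~Strebel, \emph{Quadratic Differentials}, Springer, 1984.

\bibitem{T} G.~Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 3 (1976), 697--718.

\end{thebibliography}

\end{document}
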